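\documentclass[12pt,a4paper]{article}

\usepackage{amssymb,amsmath,amsthm,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\def\hF{{\widehat F}}
\def\hD{{\widehat D}}
\def\one{{\mathbf 1}}
\def\cA{{\mathcal A}}

\title{Growth series of definable sets in free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the growth series of every first-order definable set of tuples
in a free group $F$ of rank $r\ge2$ extends meromorphically to the unit disc,
with poles only at roots of the equations $(2r-1)z^m=1$. This gives a complete
asymptotic expansion for the number of points of a given length. It applies in
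particular to $Hom(G,F)$ for every finitely generated group $G$.
\end{abstract}

\section{Introduction}

Let $F$ be the free group on a set $A$ of $r\ge 2$ elements, and put $q=2r-1$.
We start from a counting question: given a finitely generated group $G$, how
many homomorphisms $G\to F$ of a given length are there?

The structure of these homomorphisms is well understood. A choice of $n$
generators identifies $Hom(G,F)$ with the set of solutions in $F^n$ of a
system of equations, which may be taken finite \cite{guba}. Following Makanin
\cite{makanin} and Razborov \cite{razborov}, Kharlampovich and Myasnikov
\cite{km98} and Sela \cite{sela1} parametrized this set by a finite diagram of
limit groups. Alibegovi\'c \cite{ali} did the same with an arbitrary limit
group in place of $F$. The diagrams over $F$ were the first step towards the
description of all sets definable in $F$ by first-order formulas
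\cite{km06,sela5,sela6}. They are not well suited to counting, because a
homomorphism can factor through a diagram in many ways, and the modular
automorphisms distort its length.

For $x=(x_1,\dots,x_n)\in F^n$ let $|x|$ be the sum of the lengths of the
reduced words $x_i$. The {\it growth series} of $D\subset F^n$ is
\[ Z_D(z)=\sum_{x\in D}z^{|x|}. \]
The analogous series of a definable set over the $p$-adic numbers is rational,
by a theorem of Denef \cite{denef}. Much less is known over $F$. Bestvina and
Feighn stated, and Kharlampovich and Myasnikov proved \cite{km13}, that a
definable subset of $F$ is negligible or has negligible complement. Hence its
density is $0$ or $1$, up to an exponentially small error. Finer counts have
been made for sets given by quadratic equations. Park \cite{park} counted
conjugacy classes of commutators, and Chakraborty, Choi and Nag \cite{ccn}
counted elements and conjugacy classes of fixed genus in hyperbolic groups;
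see also \cite{es}. Solution sets of general systems are EDT0L languages
\cite{cde}, but this does not describe their growth series.

Rationality fails over $F$, already for $Hom(\mathbb Z^2,F)$. We prove that the
following holds in its place.

\begin{thm}[Main Theorem]\label{mainthm}
Let $D\subset F^n$ be definable by a first-order formula with parameters. Then
$Z_D$ extends to a meromorphic function on the disc $|z|<1$, and each of its
poles satisfies $qz^m=1$ for some integer $m\ge1$.

Consequently there are functions $p_1,p_2,\dots$, where $p_m(R)$ is a
polynomial in $R$ whose coefficients depend only on $R \bmod m$, such that for
every $M$ and some $c=c(D,M)$,
\[ \#\{x\in D:\ |x|=R\}=\sum_{m=1}^{M}p_m(R)\,q^{R/m}
   +O\big(R^{c}\,q^{R/(M+1)}\big). \]
\end{thm}

The theorem covers $Hom(G,F)$, the set of homomorphisms from a subgroup of $G$
that extend to $G$, the set of values of any word, and everything obtained
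from these by Boolean operations and projections. Example \ref{commuting}
shows that all the permitted poles can occur, and that the disc cannot be
enlarged.

The proof has two parts. In Section \ref{back} we show that a formula cannot
distinguish a word from a new basis element unless the word is covered by
boundedly many repeated subwords. This is a version, uniform in parameters, of
the theorem on negligible sets. In Section \ref{main} we use it to write the
indicator function of $D$ as an integer combination of patterns with rational
growth series. We do not sum these series. Instead we find one polynomial $P$
such that the coefficient of $z^R$ in $PZ_D$ is small for every $R$, and we
are free to use a different decomposition of $D$ for each $R$.

\section{Background}\label{back}

Let $T$ be a countably infinite set of new letters, called {\it variables},
and let $\hF$ be the free group on $A\cup T$. We use two deep results about
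free groups.

\begin{itemize}
\item[(F1)] The inclusion $F\subset\hF$ is elementary. This is proved in
\cite{sela6,km06} for finite $T$, and the infinite case follows by taking the
union of an elementary chain.
\item[(F2)] Every formula with parameters in $F$ and free variables $x$ is
equivalent over $F$ to a Boolean combination of formulas
\[ \exists X\,\big(U(x,X)=1\ \wedge\ \neg\exists Y\ V(x,X,Y)=1\big), \]
where $U=1$ and $V=1$ are finite systems of equations with coefficients in
$F$ \cite[Section 2]{km13}.
\end{itemize}

\noindent
By (F1), the equivalence in (F2) also holds over $\hF$.

We identify elements of $\hF$ with reduced words. An {\it interval} in a tuple
of words is a nonempty set of consecutive positions in one entry. An
{\it occurrence} of a word $v$ is an interval that spells $v$ or $v^{-1}$. A
{\it match} is the order-preserving bijection between two intervals that spell
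the same word, or the order-reversing bijection between two intervals that
spell inverse words. A family of matches generates an equivalence relation on
positions, and we speak of its {\it classes}. All positions of a class carry
the same letter, up to inversion.

In a reduced word, an interval spelling $v$ cannot meet one spelling $v^{-1}$,
since their intersection would spell its own inverse. It follows that, in a
tuple of reduced words, distinct occurrences of $v$ give distinct occurrences
of any specified subword of $v$.

\begin{definition}
Let $w$ be an entry of a tuple $h$ of reduced words. A {\it piece} of $w$ in
$h$ is an interval of $w$ that is a single position, or whose word has another
occurrence in $h$. We say that $w$ is {\it $K$-covered} in $h$ if it is a
union of at most $K$ pieces.
\end{definition}

The proof of the next lemma is the elementary step of the algorithms of
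Makanin \cite{makanin} and of Agol, Hass and Thurston \cite{aht}.

\begin{lemma}\label{elim}
Let $w$ be an entry of a tuple $h$ of reduced words. Append to $h$ the letters
of $A$, as one-letter words, and then finitely many further words, not
necessarily reduced. Suppose that $k$ matches are given in the enlarged tuple.
Call a position of $w$ {\rm isolated} if its class contains no other position
of $h$ or of $A$. Then the positions of $w$ that are not isolated lie in a
union of at most $2k$ pieces of $w$ in $h$.
\end{lemma}

\begin{proof}
Order all positions linearly, with those of $h$ and $A$ first. We show that
the last position $N$ can be deleted without increasing the number of matches
or changing the relation induced on the other positions.

Discard identity matches. A match that reverses an interval onto itself fixes
no position, and we replace it by its restriction to the left half. After
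inverting some matches, we may assume that each range ends later than the
corresponding domain. Then $N$ lies in no domain. If it lies in no range
either, we delete it. Otherwise let $g$ have the longest range among the
matches whose range contains $N$. Replace every other such match $g'$ by
$g^{-1}g'$. This does not change the classes. Now $N$ is joined only to
$g^{-1}(N)$, so we can remove this pair from $g$ and delete $N$.

By repeating this we obtain at most $k$ matches, none the identity, that
generate the relation induced on $h$ and $A$. A position of $w$ that is not
isolated lies in the domain or range of one of them. Such an interval of $w$
is a piece. Indeed, it is matched either with a letter of $A$ or with an
interval of $h$, which is a different interval because $w$ is reduced.
\end{proof}

By adding unknowns that stand for products of the old ones, we can write a
system of equations in triangular form. Each equation is then $e_1e_2e_3=1$,
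where $e_i$ is $1$, an unknown, a letter of $A$, or the inverse of one of
these. Given a solution, consider the tuple formed by the values of the
unknowns and the letters of $A$. If reduced words satisfy $u_1u_2u_3=1$, there
are unique words $v_i$ with
\[ u_1=v_1^{-1}v_2,\qquad u_2=v_2^{-1}v_3,\qquad u_3=v_3^{-1}v_1 \]
letter for letter. Thus each equation gives at most three matches. Their
classes are tracks in the sense of Dunwoody \cite{dunwoody}.

A class that avoids the entries from $A$ can be {\it relabelled}: we replace
its letter $a^{\pm1}$ by $s^{\pm1}$ at each of its positions, where $s$ is a
new variable. The result is again a solution in reduced words, and
$s\mapsto a$ takes it back to the original one.

\begin{prop}\label{generic}
For every formula $\psi(y,y_1,\dots,y_l)$ with parameters in $F$ there is $K$
with the following property. Let $w\in F$ and $b\in\hF^l$, and let $t$ be a
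variable that does not occur in $b$. If $w$ is not $K$-covered in $(w,b)$,
then $\psi(w,b)$ and $\psi(t,b)$ have the same truth value in $\hF$.
\end{prop}

\begin{proof}
We may assume that $\psi$ has the form displayed in (F2), with $U$ and $V$
triangular. Let $k$ be three times the total number of equations, and put
$K=4k+12$.

Call a solution $(y,b,X)$ of $U=1$ a {\it witness} if it does not extend to a
solution of $V=1$. If an endomorphism of $\hF$ fixing $F$ takes a solution of
$U=1$ to a witness, then that solution is a witness. In particular,
relabelling preserves witnesses. We call a witness {\it lean} if each class
that avoids $y$, $b$ and $A$ carries a variable that is used nowhere else. Any
witness can be made lean by relabelling, without changing $y$ or $b$.

\medskip
{\it Suppose $\psi(w,b)$ holds.} Take a witness. By Lemma \ref{elim}, some
position of $w=uau'$, with letter $a$, is isolated. Relabelling its class
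gives a witness for $(usu',b)$. An automorphism of $\hF$ that fixes $F$ and
$b$ takes $usu'$ to $t$. Hence $\psi(t,b)$ holds.

\medskip
{\it Suppose $\psi(t,b)$ holds.} Take a lean witness $(t,b,X)$. We first
control the cancellation caused by the substitution of $w$ for $t$.

Substitute without reducing. The matches of the witness become matches of the
unreduced words. Since the witness is lean, all copies of a position of $w$
are equivalent to that position. For the same reason, every other position
carrying a letter of $A^{\pm1}$ is equivalent to a position of $b$ or $A$.

Consider the subwords $w^{\pm1}cw^{\pm1}$ that come from consecutive
occurrences of $t^{\pm1}$ in $X$, and the words $cw^{\pm1}$ and $w^{\pm1}c$ at
the ends of the entries. Each of them can be freely reduced by cancelling at
most three pairs of mutually inverse intervals. This deletes a prefix or a
suffix of $w$ from each copy involved. Let $w_1$ be the longest prefix, and
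$w_2$ the longest suffix, deleted in this way. Add the cancelling pairs from
two subwords that realize these maxima to our matches. At most six matches are
added.

Now no position $p$ of $w_1$ or $w_2$ is isolated. Indeed, a copy of $p$
cancels either a letter of $c$ or a copy of some position $p'$ of $w$. In the
second case $p'\ne p$. Otherwise the two copies of $w$ would have opposite
signs and a conjugate of $c$ would be trivial, whereas $X$ is reduced. By
Lemma \ref{elim}, $w_1$ and $w_2$ together lie in a union of $2k+12$ pieces.
In particular $w=w_1w_0w_2$, where $w_0$ is nonempty.

Apply the automorphism $t\mapsto w_1tw_2$ to the witness, reduce, and make the
result lean. We get a witness $(w_1tw_2,b,X')$. By the choice of $w_1$ and
$w_2$, substituting $w_0$ for $t$ in it causes no cancellation. Let
$(w,b,X^*)$ be the resulting solution of $U=1$. Its matches are obtained from
those of $(w_1tw_2,b,X')$ by the same substitution. Since the latter is lean,
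we have:
\begin{itemize}
\item the class of a position of $w_0$ consists of all its copies;
\item every position of $X^*$ with a letter in $A^{\pm1}$ is equivalent to a
position of $w$, $b$ or $A$.
\end{itemize}

We claim that $(w,b,X^*)$ is a witness. Suppose that $V(w,b,X^*,Y)=1$, and use
the matches from $U$ and $V$ together. The positions of $w$ that are not
isolated lie in $2k$ pieces. Since $w$ is not $K$-covered, some position $p$
of $w_0$ is isolated. Write $w_0=uau'$ accordingly. By the two properties
above, the class of $p$ meets $X^*$ exactly in the copies of $p$. So
relabelling it gives a solution of $V=1$ that extends the image of
$(w_1tw_2,b,X')$ under $t\mapsto usu'$. Now apply the endomorphism
$s\mapsto u^{-1}tu'^{-1}$. It gives a solution of $V=1$ that extends
$(w_1tw_2,b,X')$, which is a contradiction.
\end{proof}

\begin{definition}
A {\it shape} is an element $\sigma\in\hF^n$. The {\it multiplicity} of a
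variable is its number of occurrences in $\sigma$. Letters of $A^{\pm1}$ are
called {\it constants}, and the maximal intervals of constants are the
{\it constant segments} of $\sigma$. A {\it filling} $w$ assigns a nonempty
reduced word $w_t\in F$ to each variable $t$ of $\sigma$, in such a way that
the tuple $\sigma[w]$ obtained by substitution is reduced as written. We put
\[ Z[\sigma](z)=\sum_w z^{|\sigma[w]|}, \]
where the sum is over all fillings.
\end{definition}

\begin{lemma}\label{rational}
Let $Q(z)=(1-qz)(1-z^2)$. Given $M$ and $k$, put
\[ P(z)=\prod_{m=1}^M Q(z^m)^k,\qquad d=\deg P. \]
Suppose that $\sigma$ has $\ell$ constants and at most $k$ variables, each of
multiplicity at most $M$. Then $z^{-\ell}PZ[\sigma]$ is a polynomial of degree
at most $d$, with coefficients bounded in terms of $r$, $M$ and $k$.
\end{lemma}

\begin{proof}
Let $J$ be the matrix indexed by $A^{\pm1}$, with $J_{aa'}=0$ if $a'=a^{-1}$
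and $J_{aa'}=1$ otherwise. It is symmetric, with eigenvalues $q$ and $\pm1$.
The series of reduced words with first letter $a$ and last letter $a'$ is
$G_{aa'}(z)=z\,(I-zJ)^{-1}_{aa'}$. So $QG_{aa'}$ is a polynomial of degree at
most $3$.

Whether $\sigma[w]$ is reduced depends only on the first and last letters of
the $w_t$. Hence $z^{-\ell}Z[\sigma]$ is a sum of at most $(2r)^{2k}$ products
$\prod_tG_{a_ta'_t}(z^{m_t})$, where $m_t$ is the multiplicity of $t$.
\end{proof}

\begin{example}\label{commuting}
Let $D=Hom(\mathbb Z^2,F)$ be the set of commuting pairs. A pair with both
entries nontrivial has the form $(uv^iu^{-1},uv^ju^{-1})$, where $v$ is
cyclically reduced, $uvu^{-1}$ is reduced, and $i,j$ are coprime and nonzero.
This form is unique up to replacing $(v,i,j)$ by $(v^{-1},-i,-j)$. Grouping
the pairs by $m=|i|+|j|$, we get
\[ Z_D(z)=2\,\frac{1+z}{1-qz}-1+\frac{1-z^4}{1-qz^4}
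   \sum_{m\ge2}2\varphi(m)\,H(z^m). \]
Here $\varphi$ is Euler's function, and
\[ H(z)=\frac{qz}{1-qz}+\frac{z}{1-z}+\frac{2(r-1)z^2}{1-z^2} \]
is the series of nontrivial cyclically reduced words. Every root of every
equation $qz^m=1$ is a pole of $Z_D$. These poles accumulate at each point of
the unit circle.
\end{example}

\section{Proof of Main Theorem}\label{main}

Fix a formula that defines $D$, and let $\hD\subset\hF^n$ be the set that it
defines over $\hF$. By (F1), $D=\hD\cap F^n$. Fix an integer $M\ge1$. We also
use an integer $B\ge1$, which will eventually be a small multiple of the index
of the coefficient that we estimate. A quantity is called {\it bounded} if it
is bounded in terms of the formula, $r$ and $M$. It is essential that such
bounds do not depend on $B$.

We begin with a canonical way to record the repetitions in a filling. Let
$\xi$ be a shape whose variables have multiplicity at most $M$. Let $S$ be a
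set of variables of $\xi$, and let $x=\xi[w]$. The {\it host} $h$ is the tuple
formed by the words $w_t$, $t\in S$, and the constant segments of $\xi$. We
regard its entries as disjoint intervals of $x$, using the first occurrence of
each $t$.

We {\it scan} each $w_t$, $t\in S$, with a cursor that starts at its first
position. Let $y$ be the suffix of $w_t$ that begins at the cursor. One step
of the scan is the following.

\begin{itemize}
\item[(S1)] Suppose that no prefix of $y$ of length at least $B$ has at most
$M$ occurrences in $h$. Then we call $y$ a {\it window} and end the scan of
$w_t$. If $|y|\ge B$, we note the {\it test} ``$y$ has more than $M$
occurrences in $h$''.

\item[(S2)] Otherwise let $W$ be the shortest such prefix, and let $j\le M$ be
its number of occurrences. We call $W$ a window and note the test ``$W$ has
exactly $j$ occurrences in $h$''. If $|W|>B$, we also note the test ``$W^-$
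has more than $M$ occurrences in $h$'', where $W^-$ is $W$ without its last
letter.

Read on from each of the other $j-1$ occurrences, in the direction in which it
spells $W$, for as long as it agrees with $y$. This gives $j-1$ matches
between prefixes of $y$ and other intervals of $h$. If an agreement ends at
two different letters, rather than at the end of an entry, we call those two
positions {\it stops}. Move the cursor to the first position beyond $W$ and
all these prefixes. If there is none, end the scan of $w_t$.
\end{itemize}

\noindent
Tests of the form ``more than $M$ occurrences'' are called {\it lower bounds}.
Every tested word has length at least $B$.

Consider the classes generated by all the matches found in the scans. A
position is {\it marked} if it is a stop, or lies in a window or in a constant
segment. The {\it weight} of a class with no marked position is the sum, over
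its positions, of the multiplicity of the variable $t$ whose word contains the
position. A class is {\it free} if it has no marked position and its weight is
at most $M$. Every position of $w_t$ lies in a window or in the domain of a
match, so a free class has at least two positions.

Next we merge parallel free classes. Put a {\it cut} at both ends of each
entry of $h$, each window, each stop, and each domain and range of a match. A
class has two sides, which are distinguished by the sign of its letter. Call a
side {\it singular} if some position of the class has a cut on that side.

Suppose that a side of a free class is not singular. A position of the class
and its neighbour on that side then belong to the same domains and ranges, and
the neighbour is not marked. Hence these neighbours form one free class of the
same weight, and the facing side of that class is not singular. In this way
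the free classes are joined into chains. No chain is closed, because the words
are finite and reduced. So each chain ends in two singular sides, and the
number of chains is at most the number of cuts.

The positions of a chain form disjoint occurrences of a single word. Replace
these occurrences by a new variable or its inverse, numbering and orienting
the new variables by their first occurrences. All other positions keep their
letters. This turns $w_t$ into a word $\tau_t$ in constants and new variables.
Let $\xi'$ be the shape obtained from $\xi$ by substituting $\tau_t$ for each
$t\in S$. Then $x$ is obtained from a filling of $\xi'$.

No cut lies inside an interval replaced by a variable. We can therefore regard
the windows, stops and matches as belonging to the tuple formed by the
$\tau_t$ and the constant segments of $\xi$. The {\it record} of $w$ consists
of these data, the words $\tau_t$, and the tests. A filling $w'$ of $\xi'$
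gives a filling of $\xi$, and hence a host, so it makes sense to ask whether
$w'$ passes the tests.

\begin{lemma}\label{scan}
With this notation the following hold.
\begin{itemize}
\item[(i)] If $w_t$ is $K$-covered in $h$, its scan has at most $K$ steps.
\item[(ii)] If all scans have at most $K$ steps, then the numbers of windows,
stops, matches and new variables are bounded in terms of $K$, $M$, $n$ and the
number of variables of $\xi$. The multiplicity in $\xi'$ of a new variable is
at most $M$, and at least twice the least multiplicity of a variable in $S$.
\item[(iii)] The fillings of $\xi$ with a given record correspond bijectively,
by substitution, to the fillings of $\xi'$ that pass the tests of that record.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix a cover by $K$ pieces, and consider a piece that contains the cursor.
Let $y'$ be the part of it that starts at the cursor. If $y'$ is longer than
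the window $W$, then another occurrence of $y'$ contains another occurrence of
$W$, and the corresponding match covers $y'$. So every step ends the scan or
takes the cursor beyond this piece.

(ii) Each step creates one window and fewer than $M$ matches. This bounds the
number of cuts, and hence the number of chains. The multiplicity of a new
variable is the weight of any class in its chain.

(iii) A filling of $\xi$ with the given record comes from a unique filling of
$\xi'$, and passes the tests. Conversely, take any filling of $\xi'$. The
windows and stops of the record consist of constants, so they are unchanged.
The two intervals of a recorded match spell equal or inverse words in
constants and new variables, so they still give a match after filling.

The classes of these matches are the old classes of constants, together with
one class for each position in the word assigned to a new variable. Weights
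and cuts are as before. Thus the construction of chains, applied to the
recorded windows, stops and matches, returns the words $\tau_t$. This much
does not use the tests.

Now suppose that the tests hold, and follow the scan of the new filling step
by step. The tests show that it chooses the recorded window, and in case (S2)
that the recorded occurrences of that window are the only ones. Each match
ends where it did before, either at a pair of stops or at the end of an entry.
So the cursor moves as recorded, and the record is the given one.
\end{proof}

We now iterate this construction. To decide which variables to scan, we use an
alternating sum of the kind introduced by Hoeffding \cite{hoeffding}.

\begin{lemma}\label{expansion}
There is a constant $C$, independent of $B$, such that for every $B$ there is
a set $\Theta$ with the following properties. Each $\theta\in\Theta$ has
\begin{itemize}
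\item an integer $a_\theta$ with $|a_\theta|\le C$;
\item a shape $\sigma_\theta$ with at most $C$ variables, each of multiplicity
at most $M$;
\item a list of tests. Each test concerns the number of occurrences, after
filling, of a constant subword of $\sigma_\theta$ of length at least $B$ in a
specified family of disjoint intervals of $\sigma_\theta$.
\end{itemize}
Let $\Phi_\theta(w)$ be $1$ if the filling $w$ passes these tests, and $0$
otherwise. Then for every $x\in F^n$,
\begin{equation}\label{first}
\one_D(x)=\sum_{(\theta,w):\ \sigma_\theta[w]=x}a_\theta\,\Phi_\theta(w).
\end{equation}
Moreover:
\begin{itemize}
\item[(a)] If $|x|\le R$, the sum in {\rm(\ref{first})} has at most $(R+2)^C$
terms, counting those that vanish.
\item[(b)] Suppose that $x=\sigma_\theta[w]$ and that $w$ passes all the lower
bounds of $\theta$. Then there are at most $C$ matches in $x$ such that all
copies of each position of $w$ are equivalent, and at most $CB$ classes of
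size at most $M$ contain a constant of $\sigma_\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
We proceed in rounds. At the start of a round we have a shape $\xi$ with
multiplicities at most $M$, a set $\cA$ of {\it active} variables of $\xi$,
and a formal sum $g=\sum_i\pm\zeta_i$. Each $\zeta_i$ is an $n$-tuple of
products. Each factor is, up to inversion, a variable or a subword of a
constant segment of $\xi$. The numbers of variables of $\xi$, of terms of $g$,
and of factors will be bounded at every round.

For a filling $w$ of $\xi$ and $S\subset\cA$, let $\zeta_i^S(w)\in\hF^n$ be
the result of substituting $w_t$ for $t$ when $t\in S$, and leaving all other
variables alone. Put
\[ g^S(w)=\sum_i\pm\one_\hD\big(\zeta_i^S(w)\big). \]
Initially the $i$-th entry of $\xi$ is a variable $t_i$ or is empty, according
to whether $x_i\ne1$ or $x_i=1$. All its variables are active, and $g=\xi$.
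Then $x=\xi[w]$ for a unique $w$, and $g^\cA(w)=\one_D(x)$.

In each round we write
\[ g^\cA(w)=\sum_{S\subset\cA}\Delta_S(w),\qquad
   \Delta_S(w)=\sum_{S'\subset S}(-1)^{|S\setminus S'|}g^{S'}(w). \]
Fix $S$ and $t\in S$. The condition $\zeta_i\in\hD$ is a formula in $t$ and
the other factors of $\zeta_i$. Since the number of factors is bounded, only
finitely many formulas arise. Let $K$ be a constant for which Proposition
\ref{generic} holds for all of them.

Let $S'\subset S\setminus\{t\}$. The other factors of $\zeta_i^{S'}(w)$ are
variables or subwords of entries of the host $h$ other than $w_t$, up to
inversion. So if $w_t$ is not $K$-covered in $h$, Proposition \ref{generic}
gives $g^{S'\cup\{t\}}(w)=g^{S'}(w)$ for every such $S'$, and therefore
$\Delta_S(w)=0$. By Lemma \ref{scan}(i), we may keep only the terms
$\Delta_S(w)$ for which all scans have at most $K$ steps.

Sort these terms by $S$ and by the record of $w$. For each choice, start the
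next round with the shape $\xi'$. Its active variables are the new ones. Its
formal sum is
\[ g'=\sum_{S'\subset S}(-1)^{|S\setminus S'|}
      \big(\text{$g$ with $\tau_t$ substituted for each $t\in S'$}\big). \]
When all the new active variables are filled, the value of $g'$ is
$\Delta_S(w)$. By Lemma \ref{scan}(ii), the numbers of variables, terms and
factors remain bounded.

The least multiplicity of an active variable at least doubles in each round,
and never exceeds $M$. So after $M$ rounds there are no active variables. Let
$\theta$ consist of the initial shape and all the sets $S$ and records chosen
along the way. Let $\sigma_\theta$ be the last shape, and take the tests from
all the rounds. The value of the last formal sum does not depend on the
filling, and we call it $a_\theta$. Lemma \ref{scan}(iii), applied in each
round, gives (\ref{first}).

(a) As we saw in the proof of Lemma \ref{scan}(iii), the words $\tau_t$ can be
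recovered from the windows, stops and matches whether or not the tests hold.
So $(\theta,w)$ is determined by $x$, the sets $S$, the kind of each step, and
a bounded number of intervals and matches in $x$.

(b) We take three kinds of matches in $x$:
\begin{itemize}
\item those between the occurrences of each variable of each shape in the
sequence;
\item those in the records;
\item for each lower bound, $M$ matches from the tested word to $M$ other
occurrences of it.
\end{itemize}
A class of weight greater than $M$ in some round lies in a class of $x$ of
size greater than $M$. By induction on the round, every constant of
$\sigma_\theta$ either lies in such a class, or is equivalent to a stop or to
a position of a window. All but at most $B$ positions of each window lie in a
word tested by a lower bound, and their classes have size greater than $M$.
Since the number of windows and stops is bounded, (b) follows.
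\end{proof}

It remains to remove the tests. We do this by inclusion and exclusion, in the
spirit of the cluster method of Goulden and Jackson \cite{gj}.

Let $w$ be a filling of $\sigma_\theta$, and let $E$ be a set of positions of
the words $w_t$. Let $\Phi_\theta(w|E)\in\{0,1\}$ be the outcome of the tests
when we count only those occurrences that contain no copy of a position of $w$
outside $E$. Put
\[ \gamma(\theta,w,E)=\sum_{E'\subset E}(-1)^{|E\setminus E'|}
   \Phi_\theta(w|E'). \]
Then $\Phi_\theta(w)=\sum_E\gamma(\theta,w,E)$. Let $u=u(w,E)$ be obtained
from $w$ by replacing each maximal interval outside $E$ by its own new
variable, numbering these variables in order. Substituting $u$ into
$\sigma_\theta$ gives a shape $\sigma_{\theta,u}$, whose multiplicities are at
most $M$.

The number $\gamma(\theta,w,E)$ does not depend on the letters or the lengths
of the intervals outside $E$. So it depends only on $\theta$ and $u$, and we
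write it as $\gamma(\theta,u)$. The pairs $(w,E)$ that give $u$ correspond to
the fillings of $\sigma_{\theta,u}$. Thus (\ref{first}) gives an identity of
formal power series,
\begin{equation}\label{second}
Z_D=\sum_{\theta,u}a_\theta\,\gamma(\theta,u)\,Z[\sigma_{\theta,u}],
\end{equation}
in which only finitely many terms contribute to each coefficient.

\begin{lemma}\label{cells}
Let $x=\sigma_\theta[w]$, where $|x|\le R$, and let $k\ge R/B+C$.
\begin{itemize}
\item[(i)] We have $\sum_E|\gamma(\theta,w,E)|\le\big(4(B+1)^2\big)^k$.
\item[(ii)] If $\gamma(\theta,w,E)\ne0$, then $u=u(w,E)$ has at most $k$
variables. Furthermore, there are at most $2k+C$ matches in $x$ such that at
most $CB$ classes of size at most $M$ contain a constant of
$\sigma_{\theta,u}$.
\end{itemize}
\end{lemma}

\begin{proof}
Cut each $w_t$ into consecutive {\it cells} of length $B$, the last of which
may be shorter. There are at most $k$ cells. An occurrence of a tested word
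has length at least $B$. So if it meets a copy of a cell, it does so in an
initial or a final segment of the cell.

It follows that $\Phi_\theta(w|E)$ depends only on the lengths, for each cell,
of the longest initial and final segments contained in $E$. There are at most
$(B+1)^2$ possibilities for each cell. Let $e_p\in\{0,1\}$ indicate whether
$p\in E$. The indicator function of one possibility is a product of some of
the $e_p$ and at most two factors $1-e_p$. It expands into at most four
monomials, each supported on the union of an initial and a final segment of
the cell.

The numbers $\gamma(\theta,w,E)$ are the coefficients of $\Phi_\theta(w|\cdot)$
as a multilinear polynomial in the $e_p$. This proves (i). It also shows that
if $\gamma(\theta,w,E)\ne0$, then the complement of $E$ meets each cell in at
most one interval. Hence $u$ has at most $k$ variables.

Assume that $\gamma(\theta,w,E)\ne0$. Then $\Phi_\theta(w|E')=1$ for some
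$E'$, so $w$ passes all the lower bounds, and Lemma \ref{expansion}(b)
applies. Every $p\in E$ has a copy in an occurrence of a tested word.
Otherwise $\Phi_\theta(w|E')$ would not depend on whether $p\in E'$, and the
alternating sum would vanish.

For each cell, choose an occurrence of a tested word that covers a longest
possible initial segment of a copy of the cell. Choose another that covers a
longest possible final segment. Match these occurrences with the corresponding
constant subwords of $\sigma_\theta$, and add these matches to those of Lemma
\ref{expansion}(b). Every copy of a position of $E$ is now equivalent to a
constant of $\sigma_\theta$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Main Theorem]
Take $C$ to be a positive integer, and put $k=CM+C$. Let $P$ and $d$ be given
by Lemma \ref{rational} for these $M$ and $k$. They depend only on the
formula, $r$ and $M$. We will show that
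\begin{equation}\label{estimate}
\big|[z^R]\,P(z)Z_D(z)\big|\le (R+2)^{O(1)}\,(2r)^{2R/M},
\end{equation}
where the implied constant does not depend on $R$.

Given $R\ge1$, use (\ref{second}) with $B=\lceil R/(CM)\rceil$. Then
$k\ge R/B+C$. Suppose that a pair $(\theta,u)$ contributes to the coefficient
of $z^R$ in $PZ_D$. Then $\gamma(\theta,u)\ne0$, and some filling of
$\sigma_{\theta,u}$ gives a tuple $x$ with $|x|\le R$. Choose one such filling
for each contributing pair.

By Lemma \ref{cells}(ii), $\sigma_{\theta,u}$ has at most $k$ variables. By
Lemma \ref{rational}, its contribution is $O(|\gamma(\theta,u)|)$, and it must
have at least $R-d$ constants. So all but at most $d$ positions of $x$ are
constants of $\sigma_{\theta,u}$. Applying Lemma \ref{cells}(ii) again, we
find at most $2k+C$ matches in $x$ for which the total number of classes is at
most
\[ R/M+CB+d\ \le\ 2R/M+C+d. \]

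The tuple $x$ is determined by the lengths of its entries, these matches, and
one letter for each class. So there are at most $(R+2)^{O(1)}(2r)^{2R/M}$
possibilities for $x$. For each of them, Lemma \ref{expansion}(a) and Lemma
\ref{cells}(i) bound the sum of $|\gamma(\theta,u)|$ over the pairs that give
$x$ by
\[ (R+2)^C\big(4(B+1)^2\big)^k=(R+2)^{O(1)}. \]
This proves (\ref{estimate}).

It follows that $PZ_D$ is holomorphic on the disc $|z|<(2r)^{-2/M}$. The zeros
of $P$ in this disc satisfy $qz^m=1$ for some $m\le M$. Since $M$ was
arbitrary, $Z_D$ extends meromorphically to the unit disc, with poles as
claimed.

Finally, given $M$, subtract from $Z_D$ its principal parts at the finitely
many poles with $|z|\le q^{-1/(M+1)}$. What is left is holomorphic on a
strictly larger disc. The principal parts at the roots of $qz^m=1$ contribute
a term $p_m(R)q^{R/m}$ to the coefficient of $z^R$. This gives the asymptotic
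expansion.
\end{proof}

The theorem leaves no room between rational growth series and those that
satisfy no linear differential equation.

\begin{cor}
If the growth series of a definable set satisfies a nontrivial linear
differential equation with polynomial coefficients, and in particular if it is
algebraic, then it is rational.
\end{cor}

\begin{proof}
Such a series has only finitely many singular points. After multiplying it by
finitely many factors $1-qz^m$, we get a power series with integer
coefficients that converges on the unit disc and continues analytically across
some point of its boundary. By the P\'olya--Carlson theorem \cite{carlson},
this series is rational.
\end{proof}

\begin{remark}
Apart from the location of the poles, the theorem also holds for
$D\cap(L_1\times\dots\times L_n)$, where the $L_i$ are rational subsets of
$F$. Examples are cosets of finitely generated subgroups and the monoid of
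positive words. To see this, multiply (\ref{first}) by the indicator function
of $\prod L_i$, and count in $Z[\sigma]$ only the fillings with
$\sigma[w]\in\prod L_i$. The reduced words in $L_i$ form a regular language
\cite{benois}. In Lemma \ref{rational}, sort the words $w_t$ also by the
images of $w_t$ and $w_t^{-1}$ in a finite monoid that recognizes these
languages. Each sort has a rational series. If we take for $Q$ a common
denominator and enlarge $d$, the rest of the proof is unchanged.
\end{remark}

\begin{remark}
Two questions are not settled here. First, if $Z_D$ has no pole in the unit
disc, then the theorem shows that $D$ grows subexponentially, but our
constants depend on $M$ and give no polynomial bound. Second, we have treated
only free targets. For the sets $Hom(G,L)$ of \cite{ali}, with a word metric
on a limit group $L$, the sides of a triangle agree only approximately. Our
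proof uses exact agreement, both in Proposition \ref{generic} and in the
identity (\ref{first}), and we do not know whether those growth series
continue to the unit disc.
\end{remark}

\end{document}
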